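\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\renewcommand{\P}{\mathbb P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cW}{\mathcal W}
\newcommand{\AAut}{\mathbf{Aut}}
\newcommand{\SStab}{\mathbf{Stab}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Hilb}{\mathrm{Hilb}}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\pr}{\mathrm{pr}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title[Arithmetic and polycyclic automorphism groups]{Realisation of arithmetic and polycyclic groups as automorphism groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

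\begin{document}

\begin{abstract}
We prove that every subgroup of $\GL_n(\Z)$ which is closed for the congruence topology is the automorphism group scheme of a smooth projective variety over $\Q$. This applies to $G(\Z)$, for every linear algebraic $\Q$-group $G$. It also solves the realisation problem, in characteristic zero, for discrete groups without non-abelian free subgroups: exactly the virtually polycyclic ones occur. On the other hand, there is a finitely presented group of integer matrices which does not occur, and no algorithm recognises the finitely generated subgroups of $\GL_4(\Z)$ which do.

\medskip\noindent\textsc{R\'esum\'e.}
Tout sous-groupe de $\GL_n(\Z)$, ferm\'e pour la topologie de congruence, est le sch\'ema en groupes des automorphismes d'une $\Q$-vari\'et\'e projective et lisse. C'est le cas des groupes arithm\'etiques de congruence et des groupes virtuellement polycycliques. En revanche, certains groupes de matrices enti\`eres, de pr\'esentation finie, ne s'obtiennent pas ainsi.
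\end{abstract}

\maketitle
\tableofcontents

\section{Introduction.}

Let $X$ be a smooth projective variety over a field $F$. Its automorphisms form a group scheme $\AAut(X)$, locally of finite type \cite{MO}. Which group schemes arise in this way?

Much is known for groups of finite type. An abelian variety occurs exactly when it has finitely many geometric group automorphisms. This is due to Lombardo and Maffei over $\C$ \cite{LM}, to Blanc and Brion over algebraically closed fields \cite{BB}, and to Florence over all fields \cite{F1}. Finite \'etale groups occur by Bragg \cite{Bg}, and all linear algebraic groups by Florence \cite{F2}. For the neutral component $\AAut^0(X)$, see \cite{B1} and \cite{BS}.

The group of components $\pi_0\AAut(X)$ is far less understood. Up to a finite kernel, it is a subgroup of some $\GL_n(\Z)$. Mazur asked whether it is always arithmetic \cite{Ma}. It is so for almost homogeneous varieties \cite{B2}. In general it need not be commensurable with an arithmetic group \cite{To}, nor even finitely generated (\cite{Le}, \cite{DO}, \cite{DOYZ}). These works analyse particular varieties. We are not aware of a general theorem which starts from an infinite discrete group and produces a variety.

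We prove such a theorem in characteristic zero. Every subgroup of $\GL_n(\Z)$ that can be defined by congruences, possibly infinitely many, is a full automorphism group (Theorem \ref{A}). This covers $\mathrm{Sp}_{2g}(\Z)$, $E_8(\Z)$, and all other congruence arithmetic groups. It also covers all virtually polycyclic groups, many of which are not arithmetic \cite{GP}. A complete classification of the amenable discrete automorphism groups follows (Theorem \ref{B}). Finally, we exhibit an obstruction beyond linearity over $\Z$, and show that the general realisation problem is undecidable (Theorem \ref{C}).

\subsection{Sketch of the construction.}

Let $\Gamma\subset\GL_n(\Z)$ be closed for the congruence topology, with Zariski closure $G$. We first establish a general principle. Given a smooth projective $Y$, consider a subgroup of $\AAut(Y)$ defined by stabilising subvarieties, and by algebraic conditions on jets at finitely many points. Then this subgroup is the automorphism group of another smooth projective variety.

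Apply this to $Y=E^n$, for an elliptic curve $E$. Tangent vectors at the origin and torsion points give all congruence subgroups of $G(\Z)$. But $\Gamma$ may have infinite index in $G(\Z)$. This happens for an infinite cyclic group of units in a totally real cubic field.

The discrepancy lies in a virtually abelian quotient of $\Gamma$. To remove it, we build an elliptic surface $S$ with an automorphism $\sigma$, such that the jets of $\sigma^a$ record both the integer $a$ and the powers $\lambda^a$, for prescribed algebraic numbers $\lambda$. A matrix equation such as $\gamma=M^a$ then becomes an \emph{algebraic} condition on the jets of the pair $(\gamma,\sigma^a)$. We cut out $\Gamma$ by conditions of this kind, on a product of copies of $E$ and $S$.

Several ingredients come from earlier work. Realising a stabiliser by blowing up inside a product is an idea of Lesieutre \cite{Le}. The choice of an auxiliary factor with an `orthogonal' abelian variety follows \cite{F1}. Translations on singular fibres of elliptic surfaces, and differentials at fixed points, are used in \cite{DO}. The groups in Theorem \ref{C} are Grothendieck pairs, as constructed in \cite{PT}, \cite{BG} and \cite{Bd}.

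\section{Notation.}

\subsection{Geometry over $F$.}

From now on, $F$ has characteristic zero. We fix an algebraic closure $\overline F$, and write $\overline Y$ for $Y\times_F\overline F$. A variety is \emph{nice} if it is smooth, projective and geometrically connected. \emph{Subvarieties} are closed and reduced, but may be reducible. An $F$-group scheme is \emph{realisable} if it is isomorphic to $\AAut(X)$, for a nice $F$-variety $X$. Abstract groups are viewed as constant group schemes. For a subvariety $W\subset Y$, the closed subgroup scheme $\SStab(W)\subset\AAut(Y)$ is its stabiliser.

Three standard facts will be used.

\begin{itemize}
\item Group schemes locally of finite type over $F$ are smooth. Hence their closed subgroup schemes, and the morphisms between them, are determined by $\overline F$-points.

\item Reduced varieties have a projective resolution of singularities, which is an isomorphism over the smooth locus, and which commutes with smooth morphisms and field extensions. Actions of smooth group schemes lift to it (\cite{K}, 3.36 and 3.9.1). We call it \emph{the} resolution.

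\item (\emph{Rigidity.}) Let $Y_1,\dots,Y_l$ be nice varieties over an algebraically closed field. An automorphism $g$ of $\prod Y_i$, which stabilises one fibre of each projection $\pr_i$, is a product of automorphisms of the $Y_i$. Indeed, $\pr_i\circ g$ factors through $\pr_i$, by the rigidity lemma (\cite{Mu}, \S4).
\end{itemize}

\subsection{Markings.}

If $\Phi\subset Y$ is a finite subvariety with ideal sheaf $\mathcal I$, let $\Phi^{(k)}$ be the subscheme defined by $\mathcal I^{k+1}$. A \emph{marking} $\mathfrak m=(y,\cW,Z)$ of a nice variety $Y$ consists of:
\begin{itemize}
\item a point $y\in Y(F)$;
\item a finite family $\cW$ of subvarieties of $Y$;
\item a subscheme $Z=\Phi^{(k)}$, where $k\geq1$ and $\Phi$ is a finite subvariety containing $y$.
\end{itemize}
Let $\AAut(Y,\mathfrak m)$ be the intersection of the stabilisers of $y$, of $\Phi$, and of the members of $\cW$. Restriction gives a homomorphism
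\[\res:\AAut(Y,\mathfrak m)\longrightarrow\AAut(Z).\]
Its target is a linear algebraic group, because $Z$ is finite.

\subsection{Subgroups of $\GL_n(\Z)$.}\label{groups}

A subgroup $\Gamma\subset\GL_n(\Z)$ is \emph{congruence closed} if it contains every element of $\GL_n(\Z)$ which, for each $m\geq1$, is congruent modulo $m$ to an element of $\Gamma$.

For an algebraic $\Q$-subgroup $G\subset\GL_n$, put $G(\Z):=G(\Q)\cap\GL_n(\Z)$. A \emph{congruence subgroup} of $G(\Z)$ is a subgroup containing the kernel of reduction modulo some $m$. Such subgroups are congruence closed. We need the following results.

\begin{enumerate}
\item[(G1)] Let $\Gamma$ be congruence closed, with Zariski closure $G$. Put $D:=[G^0,G^0]$. Then $\Gamma\cap D$ is a congruence subgroup of $D(\Z)$. This is a consequence of strong approximation; see \cite{LV}, Proposition 2.3.

\item[(G2)] Solvable subgroups of $\GL_n(\Z)$ are polycyclic (Mal'cev). Every virtually polycyclic group embeds in some $\GL_n(\Z)$ (Auslander, Swan). See \cite{Se}, Chapters 2 and 5.

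\item[(G3)] Virtually polycyclic subgroups of $\GL_n(\Z)$ are congruence closed (Formanek). See \cite{Se}, Chapter 4, Theorem 5.
\end{enumerate}

\section{Statement of the theorems.}

\begin{thm}\label{A}
Let $\Gamma\subset\GL_n(\Z)$ be a congruence closed subgroup.

1) There exists a nice $\Q$-variety $X$, such that $\AAut(X)\simeq\Gamma$.

2) More generally, let $K$ be a linear algebraic group over a field $F$ of characteristic zero, and let $K\to\GL_n$ be a homomorphism. Then the $F$-group scheme $\Gamma\times_{\GL_n}K$ is realisable.
\end{thm}

In 1), we thus have $\Aut(X_F)=\Gamma$ for every field $F\supset\Q$. The case $\Gamma=1$ of 2) is the characteristic zero case of the realisation theorem of \cite{F2}.

\begin{thm}\label{B}
Let $\cG$ be an \'etale group scheme, over a field $F$ of characteristic zero. Assume that $\cG(\overline F)$ has no non-abelian free subgroup; for instance, that it is amenable. The following are equivalent.

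1) The group $\cG(\overline F)$ is virtually polycyclic.

2) There exists a nice $F$-variety $X$, such that $\AAut(X)\simeq\cG$.

3) There exists a nice $F$-variety $X$, such that $\pi_0\AAut(X)\simeq\cG$.
\end{thm}

\begin{thm}\label{C}
1) There is a finitely presented subgroup of some $\GL_n(\Z)$, which is not isomorphic to $\pi_0\AAut(\overline X)$ for any nice variety $X$ in characteristic zero.

2) No algorithm decides, given finitely many matrices in $\GL_4(\Z)$, whether the group they generate is isomorphic to the automorphism group of a nice complex variety.
\end{thm}

\begin{rem}
The condition of Theorem \ref{A} is sufficient, but not necessary: congruence closed groups are finitely generated, unlike the group of \cite{Le}. We do not treat non-congruence arithmetic groups, nor positive characteristic.
\end{rem}

\section{Auxiliary results.}

\subsection{Stabilisers.}

\begin{prop}\label{stab}
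Let $Y$ be a nice $F$-variety, and let $W_1,\dots,W_s$ be subvarieties of $Y$. Then $\cG:=\bigcap_i\SStab(W_i)$ is realisable.
\end{prop}

\begin{proof}
Adding $Y$ to the list, and discarding empty members, we can assume that $s\geq1$ and that no $W_i$ is empty. Choose an integer $e\geq2$, greater than $h^0(Y,\Omega^1_Y)$ and than $\dim\AAut^0(Y)$. Let $C/F$ be the hyperelliptic curve of genus $e$ attached to a rational polynomial of degree $2e+1$, whose Galois group over $\Q$ is the full symmetric group. By Zarhin's theorem \cite{Za}, its Jacobian $J$ has geometric endomorphism ring $\Z$. Hence $J$ is geometrically simple. The surface $B:=C\times C$ has the following properties.

\begin{enumerate}
\item[(a)] Every morphism $\overline Y\to\overline B$ is constant.
\item[(b)] If $U\subset\overline B$ is the complement of a finite set, every morphism $U\to\AAut(\overline Y)$ is constant.
\end{enumerate}

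For (a), pull back $1$-forms from $C$. For (b), translate so that the morphism lands in $\AAut^0(\overline Y)$. By Chevalley's theorem, this group is an extension of an abelian variety $A'$, of dimension $<e$, by an affine group. The composite $U\to A'$ extends to $\overline B$ and factors through $\overline J\times\overline J$, so it is constant. Thus $U$ maps to an affine variety, and (b) follows from $\mathcal O(U)=\overline F$.

The group $\Aut(\overline B)$ is finite. Fix a projective embedding of $B$. For $\nu\neq\Id$ in $\Aut(\overline B)$, the $\nu$-stable hyperplane sections form a closed subset of the linear system. It is a proper subset, because hyperplanes separate points. By Bertini's theorem, there is therefore a nice $F$-curve $\Theta\subset B$, stable under no $\nu\neq\Id$. Pick distinct closed points $b_1,\dots,b_s$ of $\Theta$, whose geometric points avoid the finite sets $\overline\Theta\cap\nu(\overline\Theta)$. Let $\Sigma$ be their union. Then $\Id$ is the only automorphism of $\overline B$ stabilising $\overline\Sigma$.

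Put
\[W:=\coprod_i W_i\times b_i\subset Y\times B.\]
Let $X$ be the resolution of the blowup of $W$. It is nice. Denote by $\beta:X\to Y\times B$ and $\pi:X\to B$ the natural morphisms. As $W$ has codimension $\geq2$, its ideal sheaf is invertible at no point of $W$. It becomes invertible on $X$. So the complement of $W$ is the largest open set over which $\beta$ is an isomorphism. The action of $\cG$ on the first factor of $Y\times B$ lifts to $X$, giving
\[\tau:\cG\longrightarrow\AAut(X).\]

Let $f\in\Aut(\overline X)$, and put $U:=\overline B-\overline\Sigma$. We have $\pi^{-1}(U)=\overline Y\times U$. By (a), $\pi\circ f=\nu\circ\pi$ on this open set, for a morphism $\nu:U\to\overline B$. It extends to $\overline B$, because $\overline B$ embeds in an abelian variety. Applying this to $f^{-1}$ too, we see that $\nu$ is an automorphism.

The fibres of $\pi$ over $U$ have dimension $\dim Y$. Those over $\overline\Sigma$ contain a divisor of $\overline X$, so they have dimension $\dim Y+1$. Hence $\nu$ stabilises $\overline\Sigma$, and $\nu=\Id$. By (b), $f$ restricts to $g\times\Id$ on $\overline Y\times U$, for some $g\in\Aut(\overline Y)$. Then $\beta\circ f=(g\times\Id)\circ\beta$. It follows that $g\times\Id$ stabilises $\overline W$. Thus $g\in\cG(\overline F)$, and $f=\tau(g)$.

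Finally, since $\AAut(\overline X)$ is reduced, its action preserves the fibre of $\pi$ over a chosen point of $U$. Restriction to this fibre is a homomorphism $\AAut(\overline X)\to\AAut(\overline Y)$. By the above, it factors through $\overline\cG$, and is inverse to $\overline\tau$. So $\tau$ is an isomorphism.
\end{proof}

\subsection{Jets.}

The next result is the principle announced in the introduction. Its proof turns a condition on jets into the stability of a subvariety of a Hilbert scheme.

\begin{prop}\label{jets}
Let $\mathfrak m=(y,\cW,Z)$ be a marking of a nice $F$-variety $Y$. Let $H\subset\AAut(Z)$ be a closed $F$-subgroup. Then
\[\cG:=\res^{-1}(H)\subset\AAut(Y,\mathfrak m)\]
is realisable.
\end{prop}

\begin{proof}
Write $Z=\Phi^{(k)}$ and $d:=\dim_F\mathcal O(Z)$. Choose a closed immersion $j:Z\hookrightarrow\mathbb A^N\subset\P^N$, with $N\geq1$. Put $M:=Y\times\P^N$, and let $\AAut(Y)$ act on the first factor. A $d$-tuple of distinct points of $M$ defines a point of $\Hilb^d(M)$. Let $Y'$ be the resolution of the closure of the graph of this map. It is a nice variety, with an action $g\mapsto g'$ of $\AAut(Y)$, and with equivariant morphisms
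\[q=(q_1,\dots,q_d):Y'\longrightarrow M^d,\qquad h:Y'\longrightarrow\Hilb^d(M).\]
The morphism $q$ is an isomorphism over tuples of distinct points. The image of $h$ is the closure of the locus of reduced subschemes. Pick distinct points $p_1,\dots,p_d\in\P^N(F)$. Let $y'\in Y'(F)$ be the point above $((y,p_1),\dots,(y,p_d))$. If $g$ fixes $y$, then $g'$ fixes $y'$.

For $u\in\AAut(Z)$, let $\theta(u)$ be the image of the closed immersion
\[(u,j):Z\longrightarrow Y\times\P^N.\]
This defines a morphism $\theta:\AAut(Z)\to\Hilb^d(M)$, which is injective on $\overline F$-points. For $g\in\AAut(Y,\mathfrak m)(\overline F)$, we have
\begin{equation}\label{equiv}
g\cdot\theta(u)=\theta(\res(g)\,u).
\end{equation}

Let us check, over $\overline F$, that $\theta(u)\in h(Y')$. The subscheme $\theta(u)$ is the graph of $j\circ u^{-1}:Z\to\mathbb A^N$. This morphism extends to an affine neighbourhood of $Z$ in $Y$. So it suffices to see that $Z$ is a flat limit of reduced subschemes of $Y$. At a point of $\Phi$, in \'etale coordinates, $Z$ has ideal $(x_1,\dots,x_l)^{k+1}$. It is the flat limit, as $t\to0$, of the sets
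\[\{ta:\ a\in\mathbb N^l,\ a_1+\dots+a_l\leq k\}.\]
Indeed, these have the right cardinality, and lie on no hypersurface of degree $\leq k$.

Let $V\subset h(Y')$ be the closure of $\theta(H)$. For $g\in\AAut(Y,\mathfrak m)(\overline F)$, we claim that
\begin{equation}\label{V}
g(\overline V)=\overline V\iff\res(g)\in H(\overline F).
\end{equation}
The implication $\Leftarrow$ follows from \eqref{equiv}. Conversely, if $g$ stabilises $\overline V$, then $\theta(\overline H)$ and $g\cdot\theta(\overline H)$ are dense constructible subsets of $\overline V$. They must meet. By \eqref{equiv} and the injectivity of $\theta$, we get $\res(g)\in H(\overline F)$.

Now put $T:=Y'\times Y\times\P^N=Y'\times M$. Consider the following subvarieties of $T$.
\begin{enumerate}
\item[(i)] The fibre of the first projection over $y'$, that of the second over $y$, and those of the third over the $N+2$ points of a projective frame.
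\item[(ii)] The graphs of $q_1,\dots,q_d:Y'\to M$.
\item[(iii)] The products $Y'\times W\times\P^N$, for $W\in\cW$ and for $W=\Phi$.
\item[(iv)] The product $h^{-1}(V)_{\mathrm{red}}\times M$.
\end{enumerate}
Let $\cG'$ be the intersection of all their stabilisers. The rule $g\mapsto(g',g,\Id)$ defines a homomorphism $\cG\to\cG'$.

Conversely, take an element of $\cG'(\overline F)$. By (i) and rigidity, it has the form $(f,g,\Id)$, with $g(y)=y$. By (ii), $q\circ f=q\circ g'$. Since $q$ is birational, $f=g'$. By (iii), $g$ preserves the marking. By (iv) and \eqref{V}, $g$ belongs to $\cG(\overline F)$. Hence restriction to $\{y'\}\times Y\times\{p_1\}$ gives an inverse $\cG'\to\cG$. We conclude by Proposition \ref{stab}.
\end{proof}

\subsection{Elliptic surfaces.}

\begin{lem}\label{surface}
Let $\Omega\subset\C^\times$ be a finite set of algebraic numbers. There exist, over $\Q$, a nice surface $S$, an automorphism $\sigma$ of $S$, a nice curve $S_1\subset S$, a point $c\in S_1(\Q)$, and a finite subvariety $\Psi\subset S$ containing $c$, with the following properties.
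\begin{enumerate}
\item The automorphism $\sigma$ is the identity on $S_1$ and on $\Psi$. Its differential at $c$ is unipotent.
\item Each $\lambda\in\Omega$ is an eigenvalue of the differential of $\sigma$, at some point of $\Psi(\C)$.
\item For $k$ large enough, an automorphism of $S_\C$ which stabilises $S_1$, and is the identity on $c^{(k)}$, is the identity.
\end{enumerate}
\end{lem}

\begin{proof}
The eigenvalue $1$ will occur at $c$. So we can assume that $1\notin\Omega$, and that $\Omega$ is non-empty. For each $\lambda\in\Omega$, choose a square root $\mu$, and set
\[s_\lambda:=\frac{\mu+1}{\mu-1}\neq\pm1.\]
Let $f\in\Q[t]$ be the separable polynomial whose roots are the $s_\lambda$ and their conjugates, normalised by $f(1)=1$. Consider the Weierstrass equation
\[v^2=u^3+u^2+f(t)(u-t^2+1).\]
At $t=1$, it gives the smooth cubic $v^2=u^3+u^2+u$. Hence it defines an elliptic curve over $\Q(t)$. This curve has the rational point
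\[\xi:=(t^2-1,\ t^3-t).\]
Let $p:S\to\P^1$ be its minimal regular model. Translation by $2\xi$ extends to an automorphism $\sigma$ of $S$. Let $S_1$ be the fibre at $t=1$, and let $c$ be its origin.

Since $\xi(1)=(0,0)$ has order two, $\sigma$ is the identity on $S_1$. As $p\circ\sigma=p$, the differential of $\sigma$ at $c$ is unipotent.

At a root $s$ of $f$, the fibre of the Weierstrass model is the nodal cubic $v^2=u^3+u^2$. The total space is smooth at the node, because $f'(s)(1-s^2)\neq0$. So this cubic is the fibre of $S$, and $\sigma$ fixes its node. Let $\Psi$ consist of $c$ and of these nodes. Then (1) holds.

The function $z:=(v+u)/(v-u)$ identifies the smooth locus of the nodal cubic with the group $\mathbb G_m$. It sends $\xi(s_\lambda)$ to $(s_\lambda+1)/(s_\lambda-1)=\mu$. Hence $\sigma$ acts on the fibre over $s_\lambda$ by $z\mapsto\lambda z$. On the tangent line to the branch $z=0$ of the node, it acts by $\lambda$. This proves (2).

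For $k\geq2$, let $U_k$ be the group of automorphisms considered in (3). An element of $U_k$ preserves the linear system $|S_1|$, which is the pencil of fibres of $p$. The induced homography agrees with the identity up to order two at $t=1$, so it is the identity. Thus $U_k$ acts faithfully on the generic fibre, viewed as a curve over $\C(t)$.

The automorphism group of this curve contains the Mordell--Weil group with finite index. The latter is finitely generated by the Lang--N\'eron theorem, since a nodal fibre forces the $j$-invariant to be non-constant. So the $U_k$ form a decreasing sequence of finitely generated virtually abelian groups. Their ranks are eventually constant, and $U_k/U_{k+1}$ is then finite. But $U_k/U_{k+1}$ embeds in the complex vector space $T_cS_\C\otimes\mathrm{Sym}^{k+1}(T_c^*S_\C)$, so it is torsion-free. The sequence is therefore stationary. Its intersection is trivial, whence (3).
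\end{proof}

\section{Proof of Theorem \ref{A}.}\label{main}

\subsection{Construction of $X$.}\label{constr}

Let $G\subset\GL_n$ be the Zariski closure of $\Gamma$, over $\Q$. Put $D:=[G^0,G^0]$. By (G1), $\Gamma\cap D$ has finite index in $D(\Z)$. Choose representatives of its non-trivial cosets. Since $\Gamma$ is congruence closed, there is an integer $m\geq1$ modulo which none of them is congruent to an element of $\Gamma$. Then:
\begin{equation}\label{cong}
\text{if }\gamma\in D(\Z)\text{ is congruent mod }m\text{ to an element of }\Gamma,\text{ then }\gamma\in\Gamma.
\end{equation}

Choose a $\Q$-representation $\rho$ of $G$ with kernel $D$. The group $\rho(G(\Z))$ preserves a lattice. By (G2), its abelian subgroup $\rho(\Gamma\cap G^0)$ is finitely generated. So $\rho(\Gamma)$ has a normal subgroup of finite index which is free abelian, with basis $M_1,\dots,M_r$. Let $\Gamma_0\subset\Gamma$ be its preimage. There is a surjective homomorphism $(a_1,\dots,a_r):\Gamma_0\to\Z^r$, with kernel $\Gamma\cap D$, such that
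\begin{equation}\label{rho}
\rho(\delta)=M_1^{a_1(\delta)}\cdots M_r^{a_r(\delta)}\qquad(\delta\in\Gamma_0).
\end{equation}
Apply Lemma \ref{surface} to the set $\Omega$ of eigenvalues of the $M_j$. We get $S,\sigma,S_1,c,\Psi$. Fix $k\geq2$ as in item (3) of that lemma.

Let $\mathcal R\ni1$ be a set of representatives of $\Gamma/\Gamma_0$. Put $I:=\mathcal R\times\{1,\dots,r\}$, and identify $j$ with $(1,j)$. For $i=(x,j)\in I$, define
\[a_i(\delta):=a_j(x\delta x^{-1})\qquad(\delta\in\Gamma_0).\]
Each $a_i$ vanishes on $\Gamma\cap D$. It is thus a $\Z$-linear combination of $a_1,\dots,a_r$.

Let $\delta\in\Gamma_0$ act on $S^r$ by $(\sigma^{a_j(\delta)})_j$. The $\Gamma_0$-equivariant maps $\Gamma\to S^r$ form a variety, which evaluation on $\mathcal R$ identifies with $S^I$. The group $\Gamma$ acts on it by right translation. Each element acts by a permutation of the factors, composed with powers of $\sigma$. An element $\delta\in\Gamma_0$ acts by $(\sigma^{a_i(\delta)})_{i\in I}$.

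Replace $(S,\sigma)$ by $\Z^2$, with the matrix $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. The same recipe gives a linear action of $\Gamma$ on $(\Z^2)^I$. We obtain a faithful $\Gamma$-lattice
\[L:=\Z^n\oplus(\Z^2)^I.\]
Let $E/\Q$ be an elliptic curve without complex multiplication. Put
\[A:=E\otimes_\Z L=E^{n+2|I|},\qquad Y:=A\times S^I.\]
Define a marking $\mathfrak m=(y,\cW,Z)$ of $Y$ by
\[y:=(0,c,\dots,c),\qquad\Phi:=A[m]\times\Psi^I,\qquad Z:=\Phi^{(k)},\]
\[\cW:=\Big\{\ \{0\}\times S^I,\quad\bigcup_{i\in I}\pr_i^{-1}(c),\quad\bigcup_{i\in I}\pr_i^{-1}(S_1)\ \Big\}.\]
The group $\Gamma$ acts faithfully on $Y$, by $\Q$-automorphisms preserving $\mathfrak m$. Let $H\subset\AAut(Z)$ be the Zariski closure of $\res(\Gamma)$. Proposition \ref{jets} provides a nice $\Q$-variety $X$, with
\[\AAut(X)\simeq\cG:=\res^{-1}(H).\]

\subsection{Proof that $\AAut(X)\simeq\Gamma$.}

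We have $\Gamma\subset\cG(\Q)$, and it suffices to prove $\cG(\C)=\Gamma$. Indeed, $\cG(\C)$ is then countable. So $\cG$ is \'etale, and all its points are rational.

Pick $g\in\cG(\C)$. Let $H_0\subset H_\C$ be the Zariski closure of $\res(\Gamma_0)$. As $\Gamma_0$ has finite index, $H(\C)=\res(\Gamma)H_0(\C)$. Multiplying $g$ by an element of $\Gamma$, we can assume that $\res(g)\in H_0(\C)$. Thus, every Zariski closed condition satisfied by $\res(\Gamma_0)$ is satisfied by $\res(g)$.

\medskip\noindent\emph{Step 1: $g$ is a product.}
The group $\Gamma_0$ preserves the tangent spaces at $y$ of all the $\pr_i^{-1}(c)$ and $\pr_i^{-1}(S_1)$. Hence so does $g$. Moreover, $g$ permutes the irreducible components of each member of $\cW$. These components have distinct tangent spaces at $y$, so $g$ stabilises each of them. By rigidity,
\[g=(g_A,(g_i)_{i\in I}),\qquad g_A(0)=0,\quad g_i(c)=c,\quad g_i(S_1)=S_1.\]

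\medskip\noindent\emph{Step 2: the factor $A$.}
On $T_0A=L\otimes\Lie(E)$, an element $h\in H_0$ acts by a block diagonal matrix. Its blocks are
\[\gamma(h)\in G(\C)\qquad\text{and}\qquad\begin{pmatrix}1&\alpha_i(h)\\0&1\end{pmatrix},\quad i\in I.\]
Here $\gamma$ and the $\alpha_i$ are homomorphisms of algebraic groups. They extend the inclusion $\Gamma_0\subset G$ and the $a_i$. The linear relations between the $a_i$ hold between the $\alpha_i$. We write $\gamma(g)$ and $\alpha_i(g)$ for their values at $\res(g)$.

Since $\mathrm{End}(E_\C)=\Z$, we have $g_A\in\GL(L)$. Hence $\gamma(g)\in G(\Z)$ and $\alpha_i(g)\in\Z$. Multiplying $g$ by an element of $\Gamma_0$, we can assume that $\alpha_1(g)=\dots=\alpha_r(g)=0$. Then $\alpha_i(g)=0$ for all $i\in I$.

\medskip\noindent\emph{Step 3: the factors $S$.}
The automorphism $\sigma^*$ of the vector space $\mathcal O(c^{(k)})$ is unipotent. So there is a matrix polynomial $R$, with $(\sigma^*)^a=R(a)$ for all $a\in\Z$. Embed $c^{(k)}$ in $Z$, at the point $y$, along the $i$-th factor. An element $h\in H_0$ stabilises this subscheme, and acts on its functions by $R(\alpha_i(h))$. Indeed, this is a closed condition, which holds on $\res(\Gamma_0)$. It follows that $g_i$ is the identity on $c^{(k)}$. By Lemma \ref{surface} (3), $g_i=\Id$.

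\medskip\noindent\emph{Step 4: the matrix $\gamma(g)$ lies in $D$.}
By Jordan decomposition, there are matrix polynomials $R_{j,\lambda}$ such that
\[M_j^a=\sum_{\lambda\in\Omega}\lambda^aR_{j,\lambda}(a)\qquad(a\in\Z).\]
Fix $j$ and $\lambda$. By Lemma \ref{surface} (2), there is a tangent line, at a point of $\{0\}\times\Psi^I$ and along the $j$-th factor, on which each $\delta\in\Gamma_0$ acts by $\lambda^{a_j(\delta)}$. The group $H_0$ preserves this line, and acts on it by a character $\chi_{j,\lambda}$. By \eqref{rho}, the identity
\[\rho(\gamma(h))=\prod_{j=1}^r\ \sum_{\lambda\in\Omega}\chi_{j,\lambda}(h)\,R_{j,\lambda}(\alpha_j(h))\]
holds on $\res(\Gamma_0)$. Both sides are regular in $h$, so it holds on $H_0$.

Take $h=\res(g)$. Then $\alpha_j(h)=0$ by Step 2, and $\chi_{j,\lambda}(h)=1$ by Step 3. The right side is $\prod_jM_j^0=\Id$. Hence $\gamma(g)\in D(\Z)$.

\medskip\noindent\emph{Step 5: conclusion.}
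The groups $H(\C)$ and $\Gamma$ induce the same permutations of the finite set $\Phi(\C)$. So $g_A$ acts on $A[m]$ like some element of $\Gamma$, and $\gamma(g)$ is congruent to that element modulo $m$. By \eqref{cong}, $\gamma(g)\in\Gamma\cap D$. As an element of $\Gamma\cap D$, it acts trivially on $S^I$ and on $(\Z^2)^I$. It therefore acts on $Y$ exactly as $g$ does. This proves item 1).

\subsection{Adding a linear group.}

Extend scalars to $F$. The action on $\Z^n\otimes\Lie(E)\subset T_yY$ gives a homomorphism $H\to\GL_n$, extending the inclusion of $\Gamma$. Embed $K$ as a closed subgroup of some $\GL_e$, $e\geq1$. Let $\GL_e$ act on $\P^e=\mathbb A^e\sqcup\P^{e-1}$.

Mark $Y\times\P^e$ with the point $(y,0)$, the subscheme $Z^+:=(\Phi\times\{0\})^{(k)}$, and the subvarieties
\[\{y\}\times\P^e,\qquad Y\times\{0\},\qquad Y\times\P^{e-1},\qquad W\times\P^e\quad(W\in\cW).\]
By rigidity, the group preserving this marking is $\AAut(Y,\mathfrak m)\times\GL_e$.

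The group $\AAut(Z)\times\GL_e$ stabilises $Z^+\subset Z\times\P^e$. It acts faithfully on it, because $Z^+$ contains $Z\times\{0\}$ and $\Phi\times0^{(1)}$. So $H\times_{\GL_n}K$ is a closed subgroup of $\AAut(Z^+)$. Its preimage under restriction is $\Gamma\times_{\GL_n}K$. Item 2) now follows from Proposition \ref{jets}. \qed

\section{Proof of Theorem \ref{B}.}

The implication $2)\Rightarrow3)$ is clear.

Assume 3). Let $N^1(\overline X)$ be the lattice of divisors modulo numerical equivalence. The group $\cG(\overline F)$ acts on it with finite kernel, since the stabiliser of an ample class is of finite type (\cite{B2}, Lemma 2.2). The image has no non-abelian free subgroup, as such a subgroup would lift. By the Tits alternative in characteristic zero \cite{Ti}, the image is virtually solvable. By (G2), it is virtually polycyclic. Hence so is $\cG(\overline F)$, and 1) holds.

Assume 1), and put $\Gamma:=\cG(\overline F)$. This group is finitely generated. So the Galois action is given by a continuous homomorphism
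\[\kappa:\mathrm{Gal}(\overline F/F)\longrightarrow\Delta\subset\Aut(\Gamma),\]
with $\Delta$ finite. The group $\widetilde\Gamma:=\Gamma\rtimes\Delta$ is virtually polycyclic. By (G2), it has a faithful integral representation. Add the regular representation $\Z[\Delta]$ to it. The resulting subgroup $\widetilde\Gamma\subset\GL_n(\Z)$ is congruence closed, by (G3).

Section \ref{main} provides a marked variety $(Y,\mathfrak m)$ with $\res^{-1}(\widetilde H)=\widetilde\Gamma$, where $\widetilde H$ is the Zariski closure of $\res(\widetilde\Gamma)$. Let $H\subset\widetilde H$ be the kernel of the action on $\Z[\Delta]\otimes\Lie(E)\subset T_yY$. Then $\res^{-1}(H)=\Gamma$.

The finite group $\Delta$ acts on the projective variety $Y$. It preserves $\mathfrak m$ and normalises $H$. We can thus twist $(Y,\mathfrak m,H)_F$ by $\kappa$. For the twisted triple, $\res^{-1}(H)$ is the twist of $\Gamma$ by $\kappa$, that is, $\cG$. It is realisable by Proposition \ref{jets}, which proves 2). \qed

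\section{Proof of Theorem \ref{C}.}

\subsection{A constraint on automorphism groups.}

The following lemma is close to the computability results of Truong \cite{Tr} and Yasuda \cite{Ya}, on isomorphisms of bounded degree. We give a direct proof.

\begin{lem}\label{rec}
Let $X$ be a nice variety over $\overline F$. There is an algorithm deciding whether an element of $\GL(N^1(X))$ is induced by an automorphism of $X$.
\end{lem}

\begin{proof}
Fix very ample divisors $L_i$ spanning $N^1(X)_\Q$, and integral curves $C_j$ spanning the dual space. The variety $X$, these curves, and the embeddings given by the $L_i$ are described by finitely many constants in $\overline F$.

The first-order theory of $\overline F$ with these constants is decidable. Indeed, quantifier elimination is effective, and the relations between the constants form an ideal of a polynomial ring over $\Q$, in which membership is decidable.

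Given $u\in\GL(N^1(X))$, compute the intersection numbers
\[e:=(L_1+uL_1)^{\dim X},\qquad e_{ij}:=(uL_i\cdot C_j).\]
If one of them is $\leq0$, then $u$ is not induced by an automorphism. Otherwise, embed $X\times X$ by $L_1\boxtimes L_1$. Consider the following assertion.

\begin{quote}
There is a subset of $X\times X$, cut out by forms of degree $e$, which is the graph of a bijection $f$, and such that $\deg_{L_i}f(C_j)=e_{ij}$ for all $i,j$.
\end{quote}

This is a first-order sentence, computable from $u$. Indeed, the number of forms can be bounded by the dimension of the space of forms of degree $e$. Also, the degree of an integral curve is the largest cardinality of a finite hyperplane section.

Suppose that $u=f^*$, for an automorphism $f$. The graph of $f$ is an irreducible variety of degree $e$. It is then cut out, as a set, by forms of degree $e$: use the cones given by general linear projections. So the assertion holds.

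Conversely, suppose that the assertion holds. The graph is closed, and maps bijectively onto both factors. As $X$ is normal and the characteristic is zero, both projections are isomorphisms. So $f$ is an automorphism. The equalities $(f^*L_i\cdot C_j)=e_{ij}$ give $f^*=u$.
\end{proof}

\subsection{Fibre products.}

Lemma \ref{rec} concerns one particular representation of $\pi_0\AAut(X)$. To get an obstruction for an abstract group, we must control all its integral representations.

Call a finitely presented group $Q$ \emph{wild} if it has no non-trivial finite quotient, $H_2(Q,\Z)=0$, and its word problem is unsolvable.

\begin{lem}\label{wild}
Let $\Lambda$ be a torsion-free hyperbolic group, with a surjection onto a wild group $Q$. Then $P:=\Lambda\times_Q\Lambda$ is not isomorphic to $\pi_0\AAut(X)$, for any nice variety $X$ over $\overline F$.
\end{lem}

\begin{proof}
Put $N:=\ker(\Lambda\to Q)$. The group $P$ is generated by the diagonal, and by the pairs $(w,1)$, for $w$ in a finite set of normal generators of $N$. So it is finitely generated.

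Since $Q$ has no non-trivial finite quotient and $H_2(Q,\Z)=0$, the inclusion $P\subset\Lambda\times\Lambda$ induces an isomorphism of profinite completions (\cite{PT}; \cite{BG}, Theorem 5.1). By a theorem of Grothendieck (\cite{Gr}, Th\'eor\`eme 1.2), it follows that every representation of $P$ on a lattice extends to $\Lambda\times\Lambda$.

Assume that $P\simeq\pi_0\AAut(X)$. Extend its action on $N^1(X)$ to
\[\phi:\Lambda\times\Lambda\longrightarrow\GL(N^1(X)).\]
The group $P\cap\ker\phi$ is finite, hence trivial. So the normal subgroups $\ker\phi$ and $N\times N$ intersect trivially, and therefore commute.

Now $\Lambda$ is not cyclic, and $N\neq1$, because $Q$ has unsolvable word problem. In a non-cyclic torsion-free hyperbolic group, a non-trivial normal subgroup has trivial centraliser. Hence $\phi$ is injective.

A word $w$ in the generators of $\Lambda$ is then trivial in $Q$ if, and only if, the matrix $\phi(w,1)$ lies in $\phi(P)$. By Lemma \ref{rec}, this can be decided. This contradicts the wildness of $Q$.
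\end{proof}

\subsection{End of the proof.}

Bridson constructs a recursive sequence of finite presentations $Q_l=\langle\mathcal X\mid R_l\rangle$, on a fixed generating set, with the following properties (\cite{Bd}, Theorem 3.1). Each $Q_l$ has a compact classifying space, and is either trivial or wild. No algorithm decides which $Q_l$ are trivial.

For item 1), take a non-trivial $Q=Q_l$. The Rips construction of Haglund and Wise (\cite{HW}, Section 10) provides a torsion-free hyperbolic group $\Lambda$, linear over $\Z$, and a surjection $\Lambda\to Q$ with finitely generated kernel. As $Q$ is of type $F_3$, the 1-2-3 Theorem of \cite{BBMS} shows that $\Lambda\times_Q\Lambda$ is finitely presented. This group is linear over $\Z$, and Lemma \ref{wild} applies to it.

For item 2), fix a principal congruence subgroup $\Lambda\subset\SL_2(\Z)$, which is free of rank $\geq|\mathcal X|$. Adding generators to $\mathcal X$, and killing them in each $R_l$, we can assume that $\mathcal X$ is a basis of $\Lambda$. The group
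\[P_l:=\Lambda\times_{Q_l}\Lambda\subset\GL_4(\Z)\]
is generated by the matrices $(x,x)$, for $x\in\mathcal X$, and $(w,1)$, for $w\in R_l$. These can be computed from $l$.

If $Q_l$ is trivial, then $P_l=\Lambda\times\Lambda$ is congruence closed. It is the automorphism group of a nice complex variety, by Theorem \ref{A}. If $Q_l$ is wild, it is not. Indeed, a countable automorphism group of a nice complex variety equals its group of components, so Lemma \ref{wild} applies. An algorithm as in item 2) would thus decide which $Q_l$ are trivial, a contradiction. \qed

\end{document}
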